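# Market Incompleteness and a Single Long-Lived Asset

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levine and Zame (2002) proved that patient traders overcome missing markets in certain one-good economies, which have either no aggregate risk or a common CRRA utility. We treat smooth Markov exchange economies with aggregate risk, heterogeneous preferences and many goods. If a single long-lived asset with arbitrary nonnegative, nonzero dividends is traded, then every equilibrium approximately equates marginal rates of substitution as the discount factor $\delta$ tends to one. Equilibria converge to the complete markets allocation under every such market structure if and only if a weak axiom of revealed preference holds, apart from a borderline case. Under a nondegenerate form of the axiom, the mean squared error is $O(1-\delta)$, and this rate is sharp. In contrast, with $S$ states, $S-2$ generic one-period assets do not suffice for convergence.

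## 1 Introduction

Computations suggest that long-lived traders share transitory risks well even when they have very few assets (Telmer, 1993; Lucas, 1994). The scope of this phenomenon determines when the complete markets model is a reliable guide to economies in which most risks are not traded.

When do patient traders reach the complete markets allocation? For one consumer facing fixed prices, self-insurance is well understood (Yaari, 1976; Schechtman, 1976; Bewley, 1977). In equilibrium, however, the return on savings is endogenous and random, so a large buffer stock creates risk of its own. The benchmark answer is due to Levine and Zame (2002). They prove convergence in one-good economies with a one-period bond, convex marginal utility and no aggregate risk. With aggregate risk, they require a common constant relative risk aversion (CRRA) utility and suitably chosen assets. Their examples show that convergence can fail with other assets or with several goods. This leaves open whether there is a convergence theorem for general economies, and which assets it needs.

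In this paper we show that the answer turns on asset maturity. Suppose that one infinitely-lived asset, such as a stock or a consol, is traded alongside any other assets. We prove that in every equilibrium the traders' welfare weights move slowly, whatever the preferences and the aggregate risk. Every limit of equilibria is then a lottery over Pareto optima, and we characterize the lotteries that can arise. They reduce to the complete markets allocation when an associated static economy satisfies the weak axiom, and we obtain the exact rate of convergence. We also prove that one-period assets can deliver convergence only under a spanning condition, which generically fails when two or more markets are missing.

The proofs do not construct a self-insurance strategy. We rescale the marginal value of the long-lived asset by $1-\delta$, which makes it almost a supermartingale. Because all traders face the same asset price, a bound on the fluctuations of this value also bounds those of the welfare weights. We then average the shocks out of the budget constraints. Each of these two estimates controls the error in the other, and combining them gives the rate.

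Our results complement those of Levine and Zame (2002), whose one-period bond is not covered by our positive theorems. Green and Zhou (2005) prove near efficiency of fiat money with one good and idiosyncratic shocks. Magill and Quinzii (2000) relate welfare to the asset structure under quadratic utility. Constantinides and Duffie (1996) and Kubler and Schmedders (2001) show that incompleteness does matter when shocks are permanent or become more persistent with patience, so we hold the shock process fixed. We know of no earlier convergence theorem for general heterogeneous preferences with aggregate risk.

Several of our tools are borrowed. Welfare weights go back to Negishi (1960), and their stochastic version to Cuoco and He (2001). The supermartingale property of marginal utility is used by Schechtman (1976) and Chamberlain and Wilson (2000). Averaging through the Poisson equation is standard in stochastic approximation (Benveniste, Métivier, and Priouret, 1990).

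Section 2 states the results for a long-lived asset, and Section 3 turns to one-period assets and examples. The proofs are in Appendices A and B.

## 2 Risk sharing with a long-lived asset

### 2.1 The economy

The shock $s_t$, $t=0,1,\dots$, is a Markov chain on $\{1,\dots,S\}$ with an irreducible transition matrix $P$, stationary distribution $\pi$, and given $s_0$. We call it *nondeterministic* if some row of $P$ has at least two positive entries. All processes are adapted, and we consider only histories of positive probability.

There are $L$ perishable goods and $N\ge2$ traders, with endowments $e_i(s)\in\mathbb R^L_{++}$ and a common discount factor $\delta\in[1/2,1)$. We write
$$\varepsilon=1-\delta,\qquad \langle Y_t\rangle=\varepsilon\sum_{t=0}^\infty\delta^t\,\mathrm E Y_t .$$
Thus $\langle\cdot\rangle$ is the expectation at a geometrically distributed date. Trader $i$ maximizes $U_i=\langle u_i(x_{it})\rangle$, read as a lower limit if the series does not converge.

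**Assumption 1.** Each $u_i:\mathbb R^L_{++}\to\mathbb R$ is $C^3$, with $Du_i\gg0$ and $D^2u_i$ negative definite. Moreover, $|Du_i(x)|\to\infty$ as $x$ approaches any boundary point of the orthant.

A long-lived asset, the *tree*, pays dividends $d(s)\in\mathbb R^L_+$ that are not all zero. Dividends on initial holdings are included in endowments, and $\theta_{it}$ denotes holdings net of initial ones. At spot prices $p_t\gg0$ and tree price $q_t\ge0$, the budget constraint is
$$p_t\cdot(x_{it}-e_i(s_t))+q_t\theta_{it}=(q_t+p_t\cdot d(s_t))\theta_{i,t-1}+y_{it},\qquad \theta_{i,-1}=0, \tag{2.1}$$
where $y_{it}$ is the net cash flow from all other assets. The pair of processes $(\theta_i,y_i)$ must lie in a set $\Theta_i$. This set describes the other assets and all portfolio constraints, and it may depend on prices and on $\delta$. We call $(\Theta_i)$ the *market structure*. In an *equilibrium*, each trader optimizes, $\sum_ix_{it}=\sum_ie_i(s_t)$, and $\sum_i\theta_{it}=0$.

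Fix $b>0$ with $b\,d(s)\ll e_i(s)$ for all $i$ and $s$.

**Assumption 2.** Each $\Theta_i$ is convex, contains the plan $(\theta_i,y_i)\equiv(-b,0)$, and is closed under increasing $\theta_i$ at a single history.

Thus a trader can always buy more of the tree and can permanently sell a small amount. The leading example is the Lucas economy with positive initial shares and no short sales; see Duffie, Geanakoplos, Mas-Colell, and McLennan (1994) on existence in such models.

Throughout, $c$ and $C$ denote positive constants that may change from line to line. They do not depend on $\delta$ or on the equilibrium, and in the theorems of this section they do not depend on the market structure.

### 2.2 Welfare weights and the limit economy

Let $\Delta=\{\lambda\in\mathbb R^N_{++}:\sum_i\lambda_i=1\}$. For $\lambda\in\Delta$, let $x(\lambda,s)$ maximize $\sum_i\lambda_iu_i(x_i)$ subject to $\sum_ix_i=\sum_ie_i(s)$. By Assumption 1 and the implicit function theorem, the solution is unique, interior and $C^2$ in $\lambda$. The vector $p(\lambda,s)=\lambda_iDu_i(x_i(\lambda,s))$ does not depend on $i$. Define
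$$g_i(\lambda,s)=Du_i(x_i(\lambda,s))\cdot(x_i(\lambda,s)-e_i(s)).$$
Feasibility gives Walras' law, $\lambda\cdot g(\lambda,s)=0$. For any function $f(\lambda,s)$, put $\bar f(\lambda)=\sum_s\pi_sf(\lambda,s)$.

The *limit economy* is the static Arrow–Debreu economy with utilities $\sum_s\pi_su_i(x_i(s))$ and endowments $e_i$. Its equilibria exist and correspond to the zeros $\lambda^*$ of $\bar g$ (Negishi, 1960). With complete markets, the weights are constant and solve $\langle g(\lambda,s_t)\rangle=0$, which becomes $\bar g(\lambda)=0$ as $\delta\to1$. Given a zero $\lambda^*$, we write
$$x^*(s)=x(\lambda^*,s),\qquad g_i^*(s)=g_i(\lambda^*,s),\qquad U_i^*=\sum_s\pi_su_i(x_i^*(s)).$$
We call $\lambda^*$ *regular* if $D\bar g(\lambda^*)$ has rank $N-1$.

In any equilibrium, spot trade makes $Du_i(x_{it})$ proportional to $p_t$. Hence $x_t=x(\lambda_t,s_t)$ for a unique process $\lambda_t\in\Delta$. We choose the unit of account at each history so that $p_t=p(\lambda_t,s_t)$. Then $Du_i(x_{it})=p_t/\lambda_{it}$.

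### 2.3 Convergence to complete markets

Marginal rates of substitution across dates and states are equalized exactly when $\lambda_t$ is constant. The first theorem shows that this is nearly true from one date to the next, with no further restriction on preferences.

**Theorem 2.1 (Short-run risk sharing).** *Under Assumptions 1 and 2, every equilibrium satisfies $\langle1/\lambda_{it}\rangle\le C$ for all $i$, and*
$$\langle|\lambda_{t+1}-\lambda_t|^2\rangle\le C(1-\delta).$$

Over horizons of order $1/(1-\delta)$ the weights could still wander. Whether they can is decided by the function
$$W(\lambda)=(\lambda-\lambda^*)\cdot\bar g(\lambda)=-\lambda^*\cdot\bar g(\lambda).$$
Positivity of $W$ away from $\lambda^*$ is the weak axiom at equilibrium for the map $-\bar g$. Our main result is the following.

**Theorem 2.2 (Convergence).** *Let Assumptions 1 and 2 hold and let $\bar g(\lambda^*)=0$.*

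*(i) If $W(\lambda)>0$ for all $\lambda\ne\lambda^*$, then $\langle|x_t-x^*(s_t)|^2\rangle\to0$ along every sequence of equilibria with $\delta\to1$.*

*(ii) If*
$$W(\lambda)\ge c|\lambda-\lambda^*|^2\quad\text{for all }\lambda\in\Delta, \tag{2.2}$$
*then every equilibrium satisfies*
$$\langle|x_t-x^*(s_t)|^2\rangle+\sum_i|U_i-U_i^*|\le C(1-\delta).$$

*(iii) Suppose that $W(\lambda)<0$ for some $\lambda$, that $\lambda^*$ is regular, and that the chain is nondeterministic. Then there are market structures satisfying Assumption 2 and equilibria whose utilities converge, as $\delta\to1$, to a vector that is Pareto dominated in the limit economy.*

An informal argument explains the role of $W$. Since autarky is affordable, a trader's net trades have nonnegative value at his own marginal utilities, so $\langle g_i(\lambda_t,s_t)\rangle\ge0$. Since $\lambda_t$ moves slowly and $s_t$ moves quickly, we may replace $g_i$ by $\bar g_i$. Summing with weights $\lambda_i^*$ gives $\langle W(\lambda_t)\rangle\le0$ in the limit, which forces $\lambda_t$ to $\lambda^*$.

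The same inequalities describe what happens without the weak axiom. Call a probability measure $\nu$ on $\Delta$ *acceptable* if $\int\bar g_i\,d\nu\ge0$ for all $i$, and *strictly acceptable* if all these inequalities are strict.

**Theorem 2.3 (Characterization of limits).** *Let Assumptions 1 and 2 hold. Along any sequence of equilibria with $\delta\to1$, the laws of $(\lambda_t,s_t)$ under $\langle\cdot\rangle$ are tight on $\Delta\times\{1,\dots,S\}$. Every limit point has the form $\nu\otimes\pi$ with $\nu$ acceptable.*

*Conversely, suppose the chain is nondeterministic and some measure is strictly acceptable. Then every acceptable $\nu$ arises in this way for suitable market structures.*

In the converse, early shocks select among Pareto optima, much as sunspots do in Cass and Shell (1983).

### 2.4 Implications of the convergence theorem

Condition (2.2) involves only a finite-dimensional economy, and it can be verified in several broad classes.

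**Proposition 2.4.** *Under Assumption 1, condition (2.2) holds in each of the following cases:*

*(a) There is one good and no aggregate risk.*

*(b) All traders have the same utility $u$, and $Du$ is homogeneous of degree $-\gamma<0$.*

*(c) $u_i(x)=\sum_\ell u_{i\ell}(x_\ell)$, where each $u_{i\ell}$ has relative risk aversion at most one.*

*(d) There are two traders, and the limit economy has a unique equilibrium, which is regular.*

*Furthermore, for given utilities, the set of endowments satisfying (2.2) is open.*

By (a) and openness, convergence holds for arbitrary heterogeneous preferences over one good whenever aggregate risk is small enough. No sign condition on third derivatives is needed. Cases (b)–(d) allow any amount of aggregate risk and any number of goods.

The next result shows that the rate in Theorem 2.2 cannot be improved. We write $\mathbf 1$ for the vector of ones.

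**Proposition 2.5 (Sharpness).** *Let Assumption 1 and (2.2) hold, and let $P\gg0$. Suppose the tree is the only asset, with fixed constraints $\theta_{it}\ge-b_i$, where $b_i\ge b$. Suppose also that some $g_i^*\in\mathbb R^S$ is not a linear combination of $\mathbf 1$ and $(p(\lambda^*,s)\cdot d(s))_s$. Then for $\delta$ near one, every equilibrium satisfies*
$$\langle|x_t-x^*(s_t)|^2\rangle\ge c(1-\delta).$$

## 3 Insufficiency of short-lived assets

### 3.1 A necessary condition for convergence

Now remove the tree, and suppose that $J$ one-period assets with payoffs $a_j(s)\in\mathbb R^L$ are traded in zero net supply at prices $q_t\in\mathbb R^J$. The budget constraint becomes
$$p_t\cdot(x_{it}-e_i(s_t))+q_t\cdot z_{it}=R_{it},\qquad R_{it}=\sum_jz_{ij,t-1}\,p_t\cdot a_j(s_t),\qquad R_{i0}=0.$$
We allow any portfolio constraints under which an admissible $z_i$ remains admissible when multiplied by a $[0,1]$-valued process. We require equilibrium real wealth $|R_{it}|/|p_t|$ to be bounded across histories, by a bound that may depend on the equilibrium. This covers the usual bounded-debt formulations.

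For a zero $\lambda^*$ of $\bar g$, let $V\subset\mathbb R^S$ be the span of the vectors $(p(\lambda^*,s)\cdot a_j(s))_s$. Let $h_i$ be the solution of $(I-P)h_i=g_i^*$ with $\pi\cdot h_i=0$.

**Theorem 3.1.** *Let Assumption 1 hold, let $P\gg0$, and let $\dim V=J$. If $\langle|x_t-x^*(s_t)|^2\rangle\to0$ along some sequence of equilibria with $\delta\to1$, then either $\mathbf 1\in V$, or $h_i\in V+\mathbb R\mathbf 1$ for every $i$.*

If $g_i^*\neq0$, then $h_i$ is not constant. When $J\le S-2$, the vectors $\mathbf 1$, $h_i$ and the $J$ generators of $V$ are then linearly independent for almost all payoffs. This gives the following corollary.

**Corollary 3.2.** *Let Assumption 1 hold, with $P\gg0$, $J\le S-2$, and $g_i^*\ne0$ for some $i$. For all payoffs outside a closed null set, no sequence of equilibria with $\delta\to1$ converges to $x^*$.*

With one good, $\mathbf 1\in V$ says that some portfolio pays $1/p(\lambda^*,s)$. Up to scale, this is the return on a bond of very long maturity (Kazemi, 1992; Alvarez and Jermann, 2005). One-period assets must be designed to have this payoff, whereas the resale price of a long-lived asset adjusts in equilibrium.

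### 3.2 Examples

**Example 3.1 (Bill versus consol).** Let there be one good, i.i.d. shocks and aggregate risk. Suppose two states have the same aggregate endowment but different individual endowments.

With only a one-period riskless bond, $V$ is spanned by the nonconstant vector $p(\lambda^*,\cdot)$, so $\mathbf 1\notin V$. Every vector in $V+\mathbb R\mathbf 1$ takes the same value in the two states, while $h_i=g_i^*$ does not for some $i$. Convergence therefore fails for all preferences, however small the aggregate risk. With only a consol ($d\equiv1$), it holds at rate $1-\delta$ in every economy covered by Proposition 2.4.

**Example 3.2 (Many goods).** Let $u_i(x)=\sum_\ell\alpha_{i\ell}\log x_\ell$, with arbitrary positive coefficients and arbitrary endowments. By Proposition 2.4(c), a single tree that pays only one good, in only one state, brings every trader's utility within $C(1-\delta)$ of $U_i^*$.

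## 4 Concluding remarks

One long-lived asset lets patient traders share transitory risks in economies with aggregate risk, heterogeneous preferences and many goods. The only remaining source of inefficiency is randomness in the welfare weights, and the weak axiom removes it.

Two qualifications apply. Theorem 2.2 does not classify the borderline case in which $W\ge0$ has several zeros, and its converse assumes regularity. The converse also uses tailored market structures, so the weak axiom need not be necessary for a particular one, such as the tree alone.

## A Equilibrium bounds

**Lemma A.1.** *For all $\lambda$, $s$, $i$ and $\ell$,*
$$c\le p_\ell(\lambda,s)\le C,\qquad -\frac C{\lambda_i}\le g_i(\lambda,s)\le C-\frac c{\lambda_i},\qquad -\frac C{\lambda_i}\le u_i(x_i(\lambda,s))\le C.$$

*Proof.* Concavity and feasibility give
$$Du_i(x_i)\cdot(x_i-e_i/2)\le u_i(x_i)-u_i(e_i/2)\le C.$$
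Multiplying by $\lambda_i$ and summing gives $p\cdot\sum_ie_i\le C$, so $p$ is bounded. Some trader has $\lambda_i\ge1/N$, and hence $|Du_i(x_i)|\le C$. His bundle therefore lies in a fixed compact subset of $\mathbb R^L_{++}$, which gives $p_\ell\ge c$. The remaining bounds follow from
$$-\frac{p\cdot e_i}{\lambda_i}\le g_i\le C-\frac{p\cdot e_i}{2\lambda_i},\qquad u_i(x_i)\ge u_i(e_i)+g_i.\qquad\square$$

Define the marginal values of the dividend and of the rescaled tree by
$$k_i(\lambda,s)=\frac{p(\lambda,s)\cdot d(s)}{\lambda_i},\qquad n_{it}=\varepsilon\,\frac{q_t+p_t\cdot d(s_t)}{\lambda_{it}}.$$
We write $k_{it}=k_i(\lambda_t,s_t)$, $g_{it}=g_i(\lambda_t,s_t)$ and $A_i=n_{i0}-\langle k_{it}\rangle$.

**Lemma A.2.** *Under Assumptions 1 and 2, every equilibrium satisfies*
$$n_{it}\ge\varepsilon k_{it}+\delta\,\mathrm E_tn_{i,t+1}, \tag{A.1}$$
$$0\le bA_i\le\langle g_{it}\rangle,\qquad A_i+\langle1/\lambda_{it}\rangle\le C. \tag{A.2}$$

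*Proof.* The plan $(-b,0)$ finances a stream $\tilde x$ with $\tilde x_0\ge e_i(s_0)$, $p_0\cdot(\tilde x_0-e_i(s_0))=bq_0$, and $\tilde x_t=e_i(s_t)-b\,d(s_t)$ for $t\ge1$. Hence $U_i$ is finite. Inequality (A.1) is the first-order condition for increasing $\theta_i$ at one history. Iterating it gives $\langle k_{it}\rangle\le n_{i0}$, so $A_i\ge0$.

By convexity, $(1-\alpha)x_i+\alpha\tilde x$ is affordable for $\alpha\in(0,1]$. Thus the quotients
$$\frac{u_i((1-\alpha)x_{it}+\alpha\tilde x_t)-u_i(x_{it})}{\alpha}$$
have nonpositive mean under $\langle\cdot\rangle$. They increase as $\alpha\downarrow0$ and are uniformly bounded below at $\alpha=1$. Monotone convergence gives $\langle Du_i(x_{it})\cdot(\tilde x_t-x_{it})\rangle\le0$. Since
$$\langle Du_i(x_{it})\cdot(\tilde x_t-e_i(s_t))\rangle=\frac{\varepsilon bq_0}{\lambda_{i0}}-b\big(\langle k_{it}\rangle-\varepsilon k_{i0}\big)=bA_i,$$
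we obtain $bA_i\le\langle g_{it}\rangle\le C-c\langle1/\lambda_{it}\rangle$. $\square$

Fix any $\lambda^*\in\Delta$ and define
$$\rho(\lambda)=\sum_i\frac{(\lambda_i-\lambda_i^*)^2}{\lambda_i},\qquad X=\langle\rho(\lambda_t)\rangle+\sum_iA_i.$$
By (A.2), $X\le C$. The function $\rho$ is comparable to $|\lambda-\lambda^*|^2$ on compact subsets of $\Delta$, and to $\sum_i1/\lambda_i$ outside any neighborhood of $\lambda^*$. Hence if $f$ is $C^2$ in $\lambda$ and $|f|\le C\sum_i1/\lambda_i$, then
$$|f(\lambda,s)-f(\lambda^*,s)-Df(\lambda^*,s)(\lambda-\lambda^*)|\le C\rho(\lambda). \tag{A.3}$$
The relation $\lambda_i\propto1/\partial_1u_i(x_i)$ expresses $\lambda$ as a bounded $C^1$ function of the allocation, so we also have
$$|\lambda-\lambda^*|\le C|x(\lambda,s)-x(\lambda^*,s)|. \tag{A.4}$$

The next lemma is the central estimate.

**Lemma A.3.** *Under Assumptions 1 and 2, $\langle|\lambda_{t+1}-\lambda_t|^2\rangle\le C\varepsilon X$.*

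*Proof.* Put $k_i^*=k_i(\lambda^*,\cdot)$ and $v_i=\varepsilon(I-\delta P)^{-1}k_i^*$. The entries of $v_i$ are positive by irreducibility, are continuous in $\delta$, and tend to $\pi\cdot k_i^*>0$ as $\delta\to1$. Thus $c\le v_i\le C$.

Let $\phi_i(\lambda,s)=k_i(\lambda,s)/k_i^*(s)$, with $\phi_i=1$ when $d(s)=0$. Lemma A.1 gives $c\le\phi_i\le C/\lambda_i$. Iterating (A.1) then shows that $r_{it}:=n_{it}/v_i(s_t)\ge c$.

We drop the index $i$ and write $v_t=v(s_t)$, $k_t^*=k^*(s_t)$ and $\phi_t=\phi(\lambda_t,s_t)$. Divide (A.1) by $r_t$ and subtract the identity $v_t=\varepsilon k_t^*+\delta\mathrm E_tv_{t+1}$ to get
$$0\ge\varepsilon k_t^*\Big(\frac{\phi_t}{r_t}-1\Big)+\delta\,\mathrm E_t\Big[v_{t+1}\Big(\frac{r_{t+1}}{r_t}-1\Big)\Big].$$
Let $\psi(z)=z-1-\log z\ge0$. Substituting $z-1=\log z+\psi(z)$ and using the identity for $v_t$ again, we obtain
$$v_t\log r_t\ge\varepsilon k_t^*\log\phi_t+\delta\,\mathrm E_t[v_{t+1}\log r_{t+1}]+\delta\,\mathrm E_t[v_{t+1}\psi(r_{t+1}/r_t)].$$
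Since $v_t\log r_t$ is bounded below, iteration yields
$$v_0\log r_0\ge\langle k_t^*\log\phi_t\rangle+\frac\delta\varepsilon\langle v_{t+1}\psi(r_{t+1}/r_t)\rangle.$$
On the other hand, $v_0\log r_0\le n_0-v_0=A+\langle k_t^*(\phi_t-1)\rangle$. Therefore
$$\langle\psi(r_{t+1}/r_t)\rangle\le C\varepsilon\big(A+\langle\psi(\phi_t)\rangle\big)\le C\varepsilon X. \tag{A.5}$$
The last step applies (A.3) to $\psi\circ\phi$, which vanishes at $\lambda^*$ together with its derivative.

Now restore the index $i$. The ratio $r_{it}$ equals $\lambda_i^*/\lambda_{it}$ times a factor common to all traders. With $z_i=\log(r_{i,t+1}/r_{it})$, it follows that
$$\lambda_{i,t+1}=\frac{\lambda_{it}\exp(-z_i)}{\sum_j\lambda_{jt}\exp(-z_j)}.$$
As a vector function of $z$, the right side is 1-Lipschitz, takes values in $\Delta$, and equals $\lambda_t$ at $z=0$. Hence
$$|\lambda_{t+1}-\lambda_t|^2\le2\sum_i\min\{1,z_i^2\}\le C\sum_i\psi(\exp z_i),$$
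and (A.5) completes the proof. $\square$

**Lemma A.4.** *If $f(\lambda,s)$ is bounded and Lipschitz in $\lambda$, then for any adapted process $\lambda_t$,*
$$|\langle f(\lambda_t,s_t)-\bar f(\lambda_t)\rangle|\le C_f\big(\varepsilon+\langle|\lambda_{t+1}-\lambda_t|\rangle\big).$$

*Proof.* The function $h(\lambda,\cdot)=(I-P+\mathbf 1\pi^\top)^{-1}(f(\lambda,\cdot)-\bar f(\lambda)\mathbf 1)$ is bounded and Lipschitz in $\lambda$, and it solves $h-Ph=f-\bar f$. With $Y_t=h(\lambda_t,s_t)$, we have
$$f(\lambda_t,s_t)-\bar f(\lambda_t)=Y_t-\mathrm E_tY_{t+1}+\mathrm E_t[h(\lambda_{t+1},s_{t+1})-h(\lambda_t,s_{t+1})].$$
Apply $\langle\cdot\rangle$ and use $\langle Y_t-Y_{t+1}\rangle=\varepsilon(Y_0-\langle Y_{t+1}\rangle)$. $\square$

## B Proofs of the main results

We first identify the limits of equilibria, then derive the rate, and finally prove the two negative results.

*Proof of Theorem 2.1.* Combine (A.2) and Lemma A.3 with $X\le C$. $\square$

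*Proof of Theorem 2.3.*

**Step 1: Limits are acceptable.** Tightness follows from $\langle1/\lambda_{it}\rangle\le C$. By Theorem 2.1 and Lemma A.4, any limit point gives $f$ and $\bar f$ the same integral for every bounded Lipschitz $f$. It therefore has the form $\nu\otimes\pi$. Since $g_i$ is continuous and bounded above, $\int\bar g_i\,d\nu\ge\limsup\langle g_{it}\rangle\ge0$ along the convergent subsequence.

**Step 2: Reduction of the converse.** If $\nu$ is acceptable, then $\bar g$ is $\nu$-integrable, because it is bounded above. Mixing $\nu$ with a little of a strictly acceptable measure makes it strictly acceptable. By the law of large numbers, the mixture is a weak limit of strictly acceptable measures with finite support.

For an irreducible nondeterministic chain, the largest probability of a date-$T$ history tends to zero as $T\to\infty$. So any measure with finite support can be approximated, on the same support, by the law of a random variable $\Lambda$ known at some date $T$. By a diagonal argument, it suffices to treat such a $\Lambda$ with $\mathrm E\bar g(\Lambda)\gg0$.

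**Step 3: Construction.** For $t\ge T$, set
$$\lambda_t=\Lambda,\qquad n_{it}=\varepsilon\sum_{m\ge0}\delta^m\mathrm E_tk_i(\Lambda,s_{t+m})>0.$$
For $t<T$, define $\lambda_t\in\Delta$ and $n_{it}$ backward by
$$\lambda_{it}\propto1/\mathrm E_tn_{i,t+1},\qquad n_{it}=\varepsilon k_i(\lambda_t,s_t)+\delta\,\mathrm E_tn_{i,t+1}.$$
At every date, $q_t:=\delta\lambda_{it}\mathrm E_tn_{i,t+1}/\varepsilon$ is independent of $i$. With $p_t=p(\lambda_t,s_t)$, the process $n_{it}$ agrees with its definition in Appendix A. Each ratio $\lambda_{it}/\lambda_{jt}$ is a weighted average of its values at the successor histories, so $\lambda_t$ stays in a compact subset of $\Delta$ that does not depend on $\delta$.

Set $x_t=x(\lambda_t,s_t)$, $\theta_{it}=0$, $y_{it}=p_t\cdot(x_{it}-e_i(s_t))$, and
$$\Theta_i=\{(\theta,\alpha y_i):\theta_t\ge-b\text{ for all }t,\ \alpha\in[0,1]\}.$$
Thus each trader may take any constant fraction of a swap with cash flow $y_i$. Assumption 2 holds and markets clear. As $\delta\to1$, the law of $\lambda_t$ under $\langle\cdot\rangle$ tends to that of $\Lambda$, and $\langle g_{it}\rangle\to\mathrm E\bar g_i(\Lambda)>0$.

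**Step 4: Optimality.** For any affordable plan $(\tilde x,\tilde\theta,\alpha y_i)$, concavity and (2.1) give
$$\varepsilon[u_i(\tilde x_t)-u_i(x_{it})]\le(\alpha-1)\varepsilon g_{it}+n_{it}\tilde\theta_{t-1}-\delta\tilde\theta_t\mathrm E_tn_{i,t+1}.$$
Multiply by $\delta^t$, take expectations and sum over $t<m$. The last two terms telescope to $-\delta^m\mathrm E[\tilde\theta_{m-1}n_{im}]\le Cb\delta^m$. The utility gain is therefore at most $(\alpha-1)\langle g_{it}\rangle$, which is nonpositive for $\delta$ near one. $\square$

*Proof of Theorem 2.2.* Let $M=D\bar g(\lambda^*)$, acting on tangent vectors $w$, that is, those with $\sum_iw_i=0$. Differentiating Walras' law gives $\lambda^*\cdot Mw=0$.

**Part (i).** An acceptable $\nu$ satisfies $\int W\,d\nu=-\lambda^*\cdot\int\bar g\,d\nu\le0$, so it is the point mass at $\lambda^*$. Apply Theorem 2.3 to the bounded continuous function $|x(\lambda,s)-x^*(s)|^2$.

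**Part (ii).** Let $G=-\lambda^*\cdot g$, so that $\bar G=W$. By Lemma A.1, there is a compact $K\subset\Delta$ outside which $G(\lambda,s)\ge c\rho(\lambda)$ for all $s$. Together with (2.2), this gives $W\ge c\rho$ on all of $\Delta$.

Choose a Lipschitz function $\chi:\Delta\to[0,1]$ that has compact support and equals one on $K$. Using (A.2), Lemma A.4 for $\chi G$, and Lemma A.3, we get
$$-b\sum_i\lambda_i^*A_i\ge\langle G\rangle\ge\langle\chi W\rangle+\langle(1-\chi)G\rangle-C(\varepsilon+\sqrt{\varepsilon X})\ge c\langle\rho\rangle-C(\varepsilon+\sqrt{\varepsilon X}).$$
Hence $X\le C(\varepsilon+\sqrt{\varepsilon X})$. Since $X$ is finite, we conclude with Lemma A.3 that
$$X\le C\varepsilon,\qquad\langle|\lambda_{t+1}-\lambda_t|\rangle\le C\varepsilon. \tag{B.1}$$
Applying (A.3) to $|x(\lambda,s)-x^*(s)|^2$ gives the bound on consumption.

For utilities, put $w=\langle\lambda_t-\lambda^*\rangle$. Let $f$ be as in (A.3). Applying Lemma A.4 to its affine approximation and using (B.1), we find
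$$\langle f(\lambda_t,s_t)\rangle=\bar f(\lambda^*)+D\bar f(\lambda^*)w+O(\varepsilon). \tag{B.2}$$
For $f=g_i$, this and (A.2) give $(Mw)_i\ge-C\varepsilon$ for every $i$. Since $\lambda^*\cdot Mw=0$, it follows that $|Mw|\le C\varepsilon$. Condition (2.2) implies $w\cdot Mw\ge c|w|^2$, so $|w|\le C\varepsilon$. Finally, take $f=u_i(x_i(\lambda,s))$ in (B.2), which Lemma A.1 permits.

**Part (iii).** Suppose no measure with finite support is strictly acceptable. Then the convex hull of $\bar g(\Delta)$ is disjoint from $\mathbb R^N_{++}$, so some nonzero $\kappa\ge0$ satisfies $\kappa\cdot\bar g\le0$ on $\Delta$. This function is maximized at $\lambda^*$, so $\kappa$ is orthogonal to the range of $M$. By regularity, $\kappa$ is a positive multiple of $\lambda^*$. Thus $W\ge0$, a contradiction.

Steps 2–4 above now provide equilibria in which $U_i\to\mathrm E\sum_s\pi_su_i(x_i(\Lambda,s))$ and $\mathrm E\bar g(\Lambda)\gg0$. By Walras' law, $\Lambda$ is not constant, and hence neither is $x(\Lambda,s)$. By strict concavity, the feasible allocation $\mathrm Ex(\Lambda,\cdot)$ Pareto dominates the limit. $\square$

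*Proof of Proposition 2.4.* By Lemma A.1, $W\to\infty$ at the boundary of $\Delta$. So (2.2) holds if and only if $W>0$ away from $\lambda^*$ and $w\cdot Mw>0$ for all tangent $w\ne0$.

**Cases (a) and (b).** In both cases $p(\lambda,s)=\alpha(\lambda)p(\lambda^*,s)$ for a scalar $\alpha(\lambda)$. In (a), $p$ does not depend on $s$. In (b), each trader consumes a share of the aggregate endowment proportional to $\lambda_i^{1/\gamma}$. Thus $\bar g_i(\lambda^*)=0$ implies $\sum_s\pi_sDu_i(x_i)\cdot(x_i^*-e_i)=0$, where $x=x(\lambda,s)$. Feasibility gives $\sum_i\lambda_i^*Du_i(x_i^*)\cdot(x_i-x_i^*)=0$. Therefore
$$W(\lambda)=\sum_{s,i}\pi_s\lambda_i^*\,[Du_i(x_i^*)-Du_i(x_i)]\cdot(x_i-x_i^*).$$
This is positive for $\lambda\ne\lambda^*$. Near $\lambda^*$, it is at least $c|\lambda-\lambda^*|^2$ by negative definiteness and (A.4).

**Case (c).** We use the gross substitutes property of Dana (1993) and the implication for the weak axiom found by Arrow, Block, and Hurwicz (1959). For completeness we prove both.

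Extend $x$ and $g$ to $\mathbb R^N_{++}$ by homogeneity of degree zero. The first-order conditions give $\partial x_{i\ell}/\partial\lambda_j<0$ for $j\ne i$. The function $u_{i\ell}'(x)(x-e)$ has derivative $u_{i\ell}'+xu_{i\ell}''-eu_{i\ell}''>0$. Hence $\partial_j\bar g_i<0$ for $j\ne i$.

Let $\lambda\in\Delta\setminus\{\lambda^*\}$ and $r_i=\lambda_i/\lambda_i^*$. For $\min r<\alpha<\max r$, put $I_\alpha=\{i:r_i>\alpha\}$ and let $\lambda'=\max\{\lambda,\alpha\lambda^*\}$ coordinatewise. For $j\notin I_\alpha$, we have $\bar g_j(\lambda')<\bar g_j(\alpha\lambda^*)=0$. By Walras' law,
$$\sum_{i\in I_\alpha}\lambda_i\bar g_i(\lambda)\ge\sum_{i\in I_\alpha}\lambda_i\bar g_i(\lambda')>0.$$
Using Walras' law again,
$$W(\lambda)=-\sum_i\frac{\lambda_i\bar g_i(\lambda)}{r_i}=\int_{\min r}^{\max r}\alpha^{-2}\sum_{i\in I_\alpha}\lambda_i\bar g_i(\lambda)\,d\alpha>0.$$
The matrix $m_{ij}=\lambda_i^*\lambda_j^*\partial_j\bar g_i(\lambda^*)$ has zero row sums by homogeneity and zero column sums by Walras' law. Hence for tangent $w\neq0$,
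$$w\cdot Mw=\frac12\sum_{i\ne j}|m_{ij}|\Big(\frac{w_i}{\lambda_i^*}-\frac{w_j}{\lambda_j^*}\Big)^2>0.$$

**Case (d).** Walras' law gives $W=(\lambda_1-\lambda_1^*)\bar g_1/\lambda_2$. By Lemma A.1 and Walras' law, $\bar g_1$ is negative for $\lambda_1$ near zero and positive for $\lambda_1$ near one. It has a single zero, at which its derivative is nonzero. Both conditions follow.

**Openness.** The map $\bar g$ is $C^2$ jointly in $\lambda$ and the endowments, and the constants in Lemma A.1 are locally uniform in the endowments. Under (2.2), the zero $\lambda^*$ is regular, so it moves continuously under perturbation. On a small fixed ball around it, $D\bar g$ remains uniformly positive definite on tangent vectors. Outside that ball, $W$ remains positive by compactness and the boundary estimate. $\square$

The two negative results rest on a common lemma.

**Lemma B.1.** *Let a vector process satisfy $\zeta_t=f_t+\delta\mathrm E_t\zeta_{t+1}$, and put*
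$$B=\langle|f_t|\rangle/\varepsilon+\limsup_{T\to\infty}\delta^T\mathrm E|\zeta_T|.$$
*For $\alpha>0$, let $F(\zeta)=\sqrt{\alpha+|\zeta|^2}$ and $\Gamma_t=\mathrm E_tF(\zeta_{t+1})-F(\mathrm E_t\zeta_{t+1})\ge0$. Then $\delta^t\mathrm E|\zeta_t|\le B$ for all $t$, and $\sum_t\delta^{t+1}\mathrm E\Gamma_t\le B$.*

*Proof.* The first bound follows by iteration. The function $\tilde F=F-F(0)$ is convex and 1-Lipschitz, with $0\le\tilde F(\zeta)\le|\zeta|$. Hence
$$\tilde F(\zeta_t)\le|f_t|+\delta\tilde F(\mathrm E_t\zeta_{t+1})=|f_t|+\delta\mathrm E_t\tilde F(\zeta_{t+1})-\delta\Gamma_t.$$
Iterating gives the second bound. $\square$

*Proof of Proposition 2.5.* Suppose instead that $\langle|x_t-x^*(s_t)|^2\rangle=o(\varepsilon)$ along a sequence with $\delta\to1$. Fix the trader in the statement and drop his index. By (A.3), (A.4) and (B.1),
$$\langle|k_t-k^*(s_t)|\rangle+\langle|g_t-g^*(s_t)|\rangle=o(\sqrt\varepsilon).$$
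Let $\varepsilon\sigma_t\ge0$ be the slack in (A.1). Iteration gives $\langle\sigma_t\rangle+\lim_T\delta^T\mathrm En_T=A=O(\varepsilon)$.

Put $h_\delta=(I-\delta P)^{-1}g^*$ and define $\zeta_t=(\xi_t,\eta_t)$ by
$$\xi_t=\frac{n_t-v(s_t)}\varepsilon,\qquad\eta_t=\frac{\theta_{t-1}n_t}\varepsilon-h_\delta(s_t).$$
By (2.1) and the definition of $\sigma_t$, we have $\zeta_t=f_t+\delta\mathrm E_t\zeta_{t+1}$ with
$$f_t=\big(k_t-k^*(s_t)+\sigma_t,\ \ g_t-g^*(s_t)+\theta_t\sigma_t\big).$$
Market clearing bounds $\theta_t$ uniformly, so $B=o(\varepsilon^{-1/2})$.

Apply Lemma B.1 with $\alpha=1/\varepsilon$. For $t+1\le1/\varepsilon$ we have $\delta^{t+1}\ge1/4$. Averaging over these dates, we find a history at which
$$\Gamma_t/\varepsilon+\mathrm E_t|\zeta_{t+1}|\le CB.$$
At this history $\Gamma_t=o(\sqrt\varepsilon)$, and since $P\gg0$, we have $|\zeta_{t+1}|=o(\varepsilon^{-1/2})$ at every successor. On the ball $|\zeta|\le\varepsilon^{-1/2}$, the eigenvalues of $D^2F$ are at least $c\sqrt\varepsilon$. Hence the conditional variance of $\zeta_{t+1}$ tends to zero.

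It follows that the oscillation across successor states $s$ of
$$\eta_{t+1}-\theta_t\xi_{t+1}=\big[(I-\delta P)^{-1}(\theta_tk^*-g^*)\big](s)$$
tends to zero. Since $I-\delta P$ at most doubles oscillation, the same holds for $\theta_tk^*-g^*$. Thus $g^*$ lies in the span of $\mathbf 1$ and $k^*$, a contradiction. $\square$

*Proof of Theorem 3.1.* Fix a trader $i$. We drop his index except on $\lambda_{it}$.

**Step 1: The budget equation.** Scaling the whole portfolio toward zero and arguing as in Lemma A.2 gives $\langle g_t\rangle\ge0$ and $\langle1/\lambda_{it}\rangle\le C$. Put $\omega_t=R_t/\lambda_{it}$. Since real wealth is bounded, $\delta^t\mathrm E|\omega_t|\to0$. Scaling the portfolio down at a single history gives
$$\sigma_t:=\delta\mathrm E_t\omega_{t+1}-q_t\cdot z_t/\lambda_{it}\ge0.$$
The budget constraint reads $\omega_t=g_t-\sigma_t+\delta\mathrm E_t\omega_{t+1}$. Since $\omega_0=0$, we get $\langle\sigma_t\rangle=\langle g_t\rangle$.

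By (A.4), $g_t-g^*(s_t)\to0$ in probability under $\langle\cdot\rangle$. This difference is uniformly bounded above, so the mean of its positive part vanishes. Moreover, $\langle g_t\rangle\ge0$ and $\langle g^*(s_t)\rangle\to0$. Therefore $\langle|g_t-g^*(s_t)|\rangle\to0$ and $\langle\sigma_t\rangle\to0$.

Let $h_\delta=(I-\delta P)^{-1}g^*$, which converges to $h$, and set $\zeta_t=\omega_t-h_\delta(s_t)$. Then $\zeta_t=f_t+\delta\mathrm E_t\zeta_{t+1}$, where $f_t=g_t-g^*(s_t)-\sigma_t$ satisfies $\langle|f_t|\rangle\to0$.

**Step 2: Two Jensen gaps vanish.** Lemma B.1 with $\alpha=1$ gives $\langle\Gamma_t\rangle\to0$. Define also
$$H_t=\log\mathrm E_tF(\zeta_{t+1})-\mathrm E_t\log F(\zeta_{t+1})\ge0.$$
Since $\delta F(\zeta)\le F(\delta\zeta)$ and $F\ge1$,
$$\delta\,\mathrm E_tF(\zeta_{t+1})\le F(\zeta_t)+|f_t|+\Gamma_t\le F(\zeta_t)(1+|f_t|+\Gamma_t).$$
Taking logarithms gives
$$H_t\le\log F(\zeta_t)-\mathrm E_t\log F(\zeta_{t+1})+|f_t|+\Gamma_t-\log\delta.$$
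Because $\log F\ge0$ and $\zeta_0=-h_\delta(s_0)$ is bounded,
$$\langle H_t\rangle\le\varepsilon\log F(\zeta_0)+\langle|f_t|+\Gamma_t\rangle-\log\delta\to0.$$

**Step 3: Spanning.** We can now choose one history in each equilibrium so that $\Gamma_t+H_t+\mathrm E_t|\lambda_{t+1}-\lambda^*|\to0$. Passing to a subsequence, we may assume that these histories end in the same state. Let $\mathrm E'$ denote expectation under the corresponding row of $P$, which has full support.

Let $\hat\zeta\in\mathbb R^S$ list the values of $\zeta_{t+1}$ at the successors. Then $\hat\zeta+h_\delta$ lies in the span of the $J$ vectors whose entries are the successor values of $p_{t+1}\cdot a_j(s_{t+1})/\lambda_{i,t+1}$. These vectors converge to a basis of $V$, so their spans converge to $V$.

Suppose $\hat\zeta$ has a bounded subsequence. Since $\Gamma_t\to0$ and $F$ is strictly convex, any limit point of $\hat\zeta$ is a constant vector. Hence $h\in V+\mathbb R\mathbf 1$.

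Otherwise $|\hat\zeta|\to\infty$, and along a subsequence $\hat\zeta/|\hat\zeta|$ converges to a unit vector $\beta\in V$. From $\Gamma_t\to0$ we get $\mathrm E'|\beta_s|=|\mathrm E'\beta_s|$, so no two entries of $\beta$ have opposite signs. From $H_t\to0$ we get that no entry is zero and that $\log\mathrm E'|\beta_s|=\mathrm E'\log|\beta_s|$. Thus all entries have the same absolute value, and $\mathbf 1\in V$.

Since $i$ was arbitrary, the theorem follows. $\square$
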